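\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\title[Superuniformity on translation surfaces]
{Translation flows with square integrable observables: superuniformity and deviation exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beck proved that on the flat torus the ergodic integrals of an arbitrary square integrable function have polylogarithmic error in almost every direction. We solve the corresponding problem for every translation surface. For each $f\in L^2$, each regular starting point and almost every direction, the ergodic integral of $f$ equals the integral of a harmonic one-form up to $O((\log T)^{12})$. Its growth exponent is the top Lyapunov exponent of an explicit invariant subbundle of the Hodge bundle determined by $f$. Consequently the time that a typical billiard path spends in an arbitrary measurable subset of a rational polygon has error $O(T^{\lambda_2+\epsilon})$, where $\lambda_2$ is the second Kontsevich-Zorich exponent. In an L-shaped table this error either is polylogarithmic or has exponent exactly $1/3$.
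\end{abstract}
\maketitle

\section{Introduction}

Throughout, $S$ is a compact translation surface of genus $g\ge1$, with holomorphic one-form $\omega=dx+i\,dy$ and area measure $\mu$ of total mass one. The unit speed flow in direction $\theta$ is written $\phi^\theta_\tau$. The group $G=SL(2,\R)$ acts on translation surfaces. We put
\[
a^t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u^s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
P=\{a^tu^s: s,t\in\R\}.
\]
For $A\in G$ we identify the points, the area measure and the cohomology of $AS$ with those of $S$.

Our object of study is the ergodic integral
\[
I_T(f,p,\theta)=\int_1^T f(\phi^\theta_\tau p)\,d\tau ,
\]
where $p$ is a regular point of $S$ and nothing is assumed about $f$ except that $f\in L^2(\mu)$. Polar coordinates at $p$ show that $I_T$ is defined for almost every $\theta$. We start at time $1$ because $f$ may be singular at $p$. For bounded $f$ this makes no difference.

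When $S$ is a torus, Beck \cite{Be1,Be2} discovered that for almost every $\theta$ the difference $I_T-T\int f\,d\mu$ is $o((\log T)^{3+\epsilon})$, however irregular $f$ may be. He called this \emph{superuniformity}. His proof uses Fourier series, and it leaves open what happens in higher genus, in particular for billiards in non-integrable rational polygons. Our first result says that superuniformity holds on every surface after a homological term is subtracted. Let $\gamma^\theta_T(p)$ be the orbit segment of length $T$ starting at $p$.

\begin{theorem}\label{t:super}
Let $S$ be a translation surface and let $f\in L^2(\mu)$. There is a measurable family $h_\theta$ of harmonic one-forms on $S$ such that, for every regular point $p$ and almost every $\theta$,
\[
I_T(f,p,\theta)=\int_{\gamma^\theta_T(p)}h_\theta+O\big((\log T)^{12}\big)\qquad(T\to\infty).
\]
\end{theorem}

The implied constant depends on $S,f,p$ and $\theta$. We have not tried to optimize the power of the logarithm.

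The size of the homological term is governed by the orbit closure $\cM=\overline{GS}$. By \cite{EM,EMM} it is an affine invariant manifold, and it is the support of an ergodic $G$-invariant probability measure $\nu$. As usual we pass to a finite cover, so that $\cM$ is a connected manifold and the Hodge bundle $H^1$, with fiber $H^1(X,\R)$ at $X\in\cM$, is a vector bundle. The action of $G$ on $H^1$ is the Kontsevich-Zorich cocycle. The nonnegative Lyapunov exponents of $a^t$ satisfy $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_g\ge0$ \cite{Fo2}. If $g=1$ we put $\lambda_2=0$.

\begin{definition}[the bundles $W_\lambda$]
A nonzero $\nu$-measurable $G$-invariant subbundle of $H^1$ is \emph{irreducible} if it contains no smaller one. We denote by $W_\lambda$ the sum of all irreducible subbundles whose top Lyapunov exponent is $\lambda$.
\end{definition}

By work of Filip, recalled in Theorem~\ref{t:filip}, the $W_\lambda$ are continuous and $H^1=\bigoplus_\lambda W_\lambda$. In particular they are defined at $S$. The bundle $W_1$ is the plane spanned by $[dx]$ and $[dy]$.

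\begin{definition}[exponent of a function]
A function $f\in L^2(\mu)$ \emph{detects} $W_\lambda$ if there are $A\in G$ and a holomorphic one-form $\alpha$ on $AS$, with class in $W_\lambda\otimes\C$, such that
\[
\int_S f\,\frac{\alpha}{\omega_{AS}}\,d\mu\neq0 .
\]
Here $\omega_{AS}$ is the one-form defining $AS$. We let $\lambda(f)$ be the largest $\lambda$ such that $f$ detects $W_\lambda$, and we put $\lambda(f)=0$ if there is none.
\end{definition}

The meromorphic function $\alpha/\omega_{AS}$ belongs to $L^2(\mu)$, so the integral converges. A function detects $W_1$ exactly when its mean is nonzero.

\begin{theorem}\label{t:exp}
Let $S$ be a translation surface and let $f\in L^2(\mu)$. For every regular point $p$ and almost every $\theta$,
\[
\limsup_{T\to\infty}\frac{\log^+|I_T(f,p,\theta)|}{\log T}=\lambda(f).
\]
If $f$ detects none of the $W_\lambda$, then $I_T(f,p,\theta)=O((\log T)^{12})$.

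In particular, for functions of mean zero the exponent is at most $\lambda_2$. If $\lambda_2>0$, it equals $\lambda_2$ outside a proper closed subspace of such functions.
\end{theorem}

\head{Remark.} The exceptional set of directions has to depend on $f$. In a fixed ergodic direction no rate of convergence is valid for all of $L^2$; compare \cite{Kr}.
\medskip

For regular observables, power law deviations were found by Zorich \cite{Zo} for interval exchanges. Forni \cite{Fo2} established them on typical surfaces for functions with one square integrable derivative, and Bufetov \cite{Bu} refined these results. For an arbitrary surface, Athreya and Forni \cite{AF} proved a power saving for weakly differentiable functions, and Chaika and Eskin \cite{CE} showed that Zorich's results hold in almost every direction. Beck, Chen and Yang obtained quantitative equidistribution on non-integrable surfaces for convex test sets; see \cite{BC,BCY}. We know of no earlier rate for general measurable sets in genus $g\ge2$. As far as we know, the determination of the exponent of each given $f$ is new even for smooth functions.

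The proof of Theorem~\ref{t:super} uses Forni's idea \cite{Fo1} of approaching the cohomological equation through Cauchy-Riemann operators and boundary values of their resolvents. The additional point is that the resulting closed forms have bounded increments along almost every Teichm\"uller ray, when they are measured on the renormalized surfaces (Lemma~\ref{l:identities}). This takes the place of smoothness of $f$. Their cohomology classes therefore follow the Kontsevich-Zorich cocycle up to bounded errors. To obtain Theorem~\ref{t:exp} we combine this fact with the theorem of Bonatti, Eskin and Wilkinson \cite{BEW} on $P$-invariant measures on projective bundles, and with \cite{CE,Fi}.

\section{Applications and the detection criterion}

\subsection{A dichotomy for functions}
In genus two the symplectic complement of $W_1$ is a plane, so it equals $W_{\lambda_2}$. Here $\lambda_2=1/3$ if $\omega$ has a double zero, and $\lambda_2=1/2$ otherwise \cite{Ba}. If $\cM$ is a connected component of a stratum, the complement of $W_1$ is irreducible \cite{EFW} and $\lambda_2>0$ \cite{Fo2}. In these cases Theorem~\ref{t:exp} takes the following form.

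\begin{corollary}\label{c:dichotomy}
Suppose that $g=2$, or that $g\ge2$ and $GS$ is dense in a component of a stratum. Let $f\in L^2(\mu)$ have mean zero. Then one of the following holds for every regular $p$ and almost every $\theta$:
\begin{itemize}
\item[(i)] $I_T(f,p,\theta)=O((\log T)^{12})$;
\item[(ii)] $\limsup_{T\to\infty}\log|I_T(f,p,\theta)|/\log T=\lambda_2$.
\end{itemize}
Case \textup{(i)} occurs if and only if $\int f\,\alpha/\omega_{AS}\,d\mu=0$ for all $A\in G$ and all holomorphic one-forms $\alpha$ on $AS$.
\end{corollary}

Thus on a typical surface no fixed function has an exponent strictly between $0$ and $\lambda_2$ for a positive measure set of directions. Case (i) does occur for nonzero functions. In genus two every $\alpha/\omega_{AS}$ is even under the hyperelliptic involution, so (i) holds for all odd $f$.

\subsection{Billiards in rational polygons}
Let $\Delta$ be a polygon whose angles are rational multiples of $\pi$, and let $B\subset\Delta$ be measurable. For the billiard path of length $T$ with initial condition $(p,\theta)$, put
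\[
D_T(B,p,\theta)=(\text{time spent in }B)-T\,\frac{\operatorname{area}B}{\operatorname{area}\Delta}.
\]

\begin{corollary}
Let $\lambda_2<1$ be the second exponent of the orbit closure of the unfolding of $\Delta$.
\begin{itemize}
\item[(a)] For every measurable $B\subset\Delta$ there is $\lambda(B)\in[0,\lambda_2]$ such that, for every interior point $p$ and almost every $\theta$,
\[
\limsup_{T\to\infty}\frac{\log^+|D_T(B,p,\theta)|}{\log T}=\lambda(B).
\]
\item[(b)] If $\Delta$ is an L-shaped table, then either $\lambda(B)=1/3$, or $D_T=O((\log T)^{12})$ for every interior $p$ and almost every $\theta$. There is a nonconstant integrable harmonic function $m_0$ on $\Delta$ such that $\lambda(B)=1/3$ whenever $\int_Bm_0\neq0$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $S$ be the unfolding, scaled to area one, and let $f$ be the lift of $1_B$ minus its mean. Part (a) is Theorem~\ref{t:exp}.

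An L-shaped table unfolds to a genus two surface with a double zero, made of four copies of $\Delta$. So Corollary~\ref{c:dichotomy} gives the dichotomy in (b). The group permuting the copies is generated by the hyperelliptic involution and a reflection $r$ with $r^*\omega=\bar\omega$. The antilinear involution $\alpha\mapsto\overline{r^*\alpha}$ preserves the line of holomorphic forms orthogonal to $\omega$, so it fixes some $\alpha\ne0$ in that line. The function $m=\alpha/\omega$ is nonconstant, has mean zero, is even, and satisfies $m\circ r=\bar m$. Hence $m_0=\re m$ descends to $\Delta$, and $\int fm\,d\mu$ is a nonzero constant times $\int_Bm_0$.
\end{proof}

\section{Construction of a holomorphic family of closed forms}\label{s:construction}

Functions and forms are complex valued. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$, and $|E|$ for the Lebesgue measure of a set $E$.

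\subsection{The Teichm\"uller disk}
Let $\HH$ be the upper half plane, with its metric of curvature $-1$. For $z=\xi+i\eta\in\HH$ with $\eta=e^{-2t}$, put $S_z=a^tu^\xi S$. Then $S_i=S$, and every surface in $GS$ is a rotation of some $S_z$. The one-form defining $S_z$ is $\eta^{-1/2}\omega_z$, where
\[
\omega_z=dx+z\,dy .
\]
For any $z\in\C$ let $Y_z=\partial_y-z\,\partial_x$. If $z\in\HH$, this vector field has type $(0,1)$ on $S_z$. If $\xi\in\R$, then $Y_\xi$ is real and is vertical on $a^tu^\xi S$.

For a one-form $\beta=\beta^xdx+\beta^ydy$ we have $\beta(Y_z)=\beta^y-z\beta^x$. Its pointwise norm and its $L^2$ norm on $S_z$ are given by
\[
|\beta|_z^2=\eta\,|\beta^x|^2+\eta^{-1}|\beta(Y_\xi)|^2,\qquad
\|\beta\|_z^2=\int|\beta|_z^2\,d\mu .
\]
The spaces of closed and of exact $L^2$ forms do not depend on $z$. For $b\in H^1(S,\C)$, the Hodge norm $\|b\|_z$ is the least value of $\|\beta\|_z$ over closed forms in the class $b$. It is attained by the form that is harmonic on $S_z$. All these norms change by a bounded factor when $z$ moves a bounded hyperbolic distance.

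\subsection{The cohomological equation in a complex direction}
Fix a Lagrangian subspace $\cL\subset H^1(S,\R)$. Let $Z$ be the Hilbert space of closed $L^2$ forms whose class lies in $\cL\otimes\C$. The next lemma is a version, for closed forms, of \cite[Proposition 3.2]{Fo1}.

\begin{lemma}\label{l:solve}
For $z=\xi+i\eta\in\HH$, the map $\beta\mapsto\beta(Y_z)$ is a bijection from $Z$ to $L^2(\mu)$, and
\begin{equation}\label{e:isometry}
\|\beta(Y_z)\|=\eta^{1/2}\|\beta\|_z\qquad(\beta\in Z).
\end{equation}
Its inverse $R_z$ depends holomorphically on $z$.
\end{lemma}

\begin{proof}
Since $\cL$ is Lagrangian, $\int\beta\wedge\bar\beta=0$ for $\beta\in Z$. Equivalently,
\begin{equation}\label{e:real}
\langle\beta^x,\beta^y\rangle\in\R .
\end{equation}
We have $\beta(Y_z)=\beta(Y_\xi)-i\eta\beta^x$. When we expand the square of its norm, the cross term vanishes by \eqref{e:real}. This gives \eqref{e:isometry}.

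Given $f\in L^2(\mu)$, let $\sigma$ be the $(0,1)$-form on $S_z$ with $\sigma(Y_z)=f$. Hodge theory gives $\sigma=\bar\partial v+\bar\alpha$, with $dv\in L^2$ and $\alpha$ holomorphic. By \eqref{e:isometry}, the projection $\cL\otimes\C\to H^{0,1}(S_z)$ is injective. Both spaces have dimension $g$, so it is onto. Thus there is a harmonic form $h\in Z$ on $S_z$ whose $(0,1)$ part is $\bar\alpha$, and $\beta=dv+h$ satisfies $\beta(Y_z)=f$.

Finally, $R_z$ is the inverse of an invertible bounded operator that is affine in $z$.
\end{proof}

From now on we fix $f\in L^2(\mu)$ and set
\[
\beta_z=R_zf,\qquad c(z)=[\beta_z]\in\cL\otimes\C,\qquad Q(z)=\im z\,\|\beta_z^x\|^2 .
\]

\begin{lemma}\label{l:identities}
Let $z,w\in\HH$.
\begin{itemize}
\item[(a)] The holomorphic function $H_f(z)=\langle\beta^x_z,f\rangle$ satisfies $\im H_f=Q$ and $|H_f(z)|\le\|f\|^2/\im z$. In particular $Q$ is a nonnegative harmonic function.
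\item[(b)] We have $\beta_z-\beta_w=(z-w)R_z\beta_w^x$, and
\begin{equation}\label{e:increment}
\|\beta_z-\beta_w\|_z=\frac{|z-w|}{\sqrt{\im z\,\im w}}\;Q(w)^{1/2}.
\end{equation}
\item[(c)] If $\alpha$ is holomorphic on $S_z$, then $\int\alpha\wedge\beta_z=\int f\,\alpha/\omega_z\,d\mu$.
\end{itemize}
\end{lemma}

The fraction in \eqref{e:increment} depends only on the hyperbolic distance between $z$ and $w$.

\begin{proof}
(a) Since $f=\beta_z^y-z\beta_z^x$, we have $H_f(z)=\langle\beta^x_z,\beta^y_z\rangle-\bar z\|\beta_z^x\|^2$. By \eqref{e:real} its imaginary part is $Q(z)$. By \eqref{e:isometry}, $\|\beta_z^x\|\le\|f\|/\im z$.

(b) We have $\beta_w(Y_z)=f+(w-z)\beta_w^x$. Therefore $(\beta_z-\beta_w)(Y_z)=(z-w)\beta^x_w$, and Lemma~\ref{l:solve} gives both assertions.

(c) This follows from $\omega_z\wedge\beta=\beta(Y_z)\,dx\wedge dy$.
\end{proof}

\subsection{Boundary values}
For $w\in\HH$ let $J_w=\{\xi\in\R:|\xi-\re w|\le\im w\}$. For a function $F$ on $\HH$ and $\xi\in J_w$, let $F^*_w(\xi)$ be the supremum of $|F(z)|$ over the region $|\re z-\xi|\le\im z\le\im w$.

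We use three classical facts; see \cite{Ga,Ko}. First, nonnegative harmonic functions, and holomorphic functions with nonnegative imaginary part, have finite nontangential limits almost everywhere. Second, a holomorphic function with nontangential limit zero on a set of positive measure vanishes identically (Privalov). Third, a nonnegative harmonic function $U$ satisfies
\[
|\{\xi\in J_w:U^*_w(\xi)>s\,U(w)\}|\le C|J_w|/s .
\]
If $H$ is holomorphic and $\im H\ge0$, we can apply the third fact to $U=\re\sqrt{-iH}$, which is comparable to $|H|^{1/2}$. This gives
\begin{equation}\label{e:weak}
|\{\xi\in J_w:H^*_w(\xi)>s\,|H(w)|\}|\le Cs^{-1/2}|J_w| .
\end{equation}

\begin{lemma}\label{l:maximal}
The function $c$ has a finite nontangential limit $c(\xi)$ at almost every $\xi\in\R$. For $w\in\HH$ and $s>0$, the function $F(z)=\|c(z)-c(w)\|_w$ satisfies
\[
|\{\xi\in J_w:F_w^*(\xi)>s\,Q(w)^{1/2}\}|\le Cs^{-1/2}|J_w|,
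\]
where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
Let $\eta=\im w$. If $Q(w)=0$ then $c$ is constant, by \eqref{e:increment}. Otherwise write $\beta^x_w=(Q(w)/\eta)^{1/2}k$ with $\|k\|=1$.

Let $h$ run through an orthonormal basis, for $\|\cdot\|_w$, of the forms in $Z$ that are harmonic on $S_w$. The numbers $\langle\beta_z-\beta_w,h\rangle_w$ are orthonormal coordinates of $c(z)-c(w)$. By \eqref{e:isometry}, the function $k'=\eta^{-1/2}h(Y_w)$ has norm one. Polarizing \eqref{e:isometry} and using Lemma~\ref{l:identities}(b), we get
\[
\langle\beta_z-\beta_w,h\rangle_w
=Q(w)^{1/2}\,\frac{z-w}{\eta}\Big(\langle k,k'\rangle+(z-w)\langle(R_zk)^x,k'\rangle\Big).
\]
By polarization again,
\[
\langle(R_zk)^x,k'\rangle=\frac14\sum_{l=0}^3i^lH_{k+i^lk'}(z).
\]
By Lemma~\ref{l:identities}(a), the four functions on the right have nonnegative imaginary part, and their moduli at $w$ are at most $4/\eta$. This proves the existence of the limits. In the region defining $F_w^*$ we have $|z-w|\le3\eta$, so the inequality follows from \eqref{e:weak}.
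\end{proof}

A \emph{cell of generation $n\ge0$} is an interval $[k4^{-n},(k+1)4^{-n})$ with $k\in\mathbb Z$. Let $I_n(\xi)$ be the one that contains $\xi$, and put
\[
z_n=z_n(\xi)=(\text{midpoint of }I_n(\xi))+i4^{-n},\qquad z_\infty=\xi .
\]
The cell $I_n(\xi)$ determines $z_0,\dots,z_n$. The point $z_n$ lies within bounded hyperbolic distance of $z_{n+1}$ and of $\xi+i4^{-n}$.

\begin{corollary}\label{c:bounds}
For almost every $\xi$ there is a constant $C$ such that, for all finite $j\ge0$ and all $n$ with $j\le n\le\infty$,
\[
Q(z_j)\le C,\quad
\|\beta_{z_{j+1}}-\beta_{z_j}\|_{z_{j+1}}\le C,\quad
\|c(z_n)-c(z_j)\|_{z_j}\le C(1+j)^4 .
\]
\end{corollary}

\begin{proof}
The first bound holds because $Q$ has a finite nontangential limit. The second then follows from \eqref{e:increment}. For the third, apply Lemma~\ref{l:maximal} with $w=z_j$ and $s=j^4$ on every cell of generation $j$ in a bounded interval. The exceptional sets have total measure $O(j^{-2})$, so the Borel-Cantelli lemma gives the bound for large $j$. The remaining $j$ are covered by the convergence of $c(z_n)$.
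\end{proof}

\section{Proof of Theorem~\ref{t:super}}\label{s:super}

Fix a regular point $p$, and let $p(\xi,\tau)$ be its image under the time $\tau$ flow of $Y_\xi$. As $\xi$ ranges over $\R$ we obtain all upward directions, with speed $\sqrt{1+\xi^2}$. The downward directions are treated by replacing $\omega$ with $-\omega$. We restrict $\xi$ to one cell of generation $0$. Constants may depend on this cell, on $S$ and on $p$.

\subsection{Geometry of the renormalized surfaces}
For a translation surface $X$ of area one, let $\ell(X)$ be the minimum of $1$ and the length of the shortest noncontractible loop.

\begin{lemma}\label{l:sobolev}
If $v$ is a real function on $X$ with median zero and $dv\in L^2$, then $\|v\|_{L^q}\le q\,\ell(X)^{-1}\|dv\|_{L^2}$ for all $q\ge2$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(X)$. We first show that a smooth domain $D$ with boundary length $L$ satisfies
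\[
\min(\mu(D),1-\mu(D))^{1/2}\le L/\ell .
\]
This is clear if $L\ge\ell$. Otherwise each boundary curve bounds a disk. Since $X$ is nonpositively curved, these disks have total area at most $L^2/4\pi$. The complement of their union is connected, so it lies in $D$ or in $X\setminus D$. The inequality follows.

By the coarea formula, $\|\psi\|_{L^2}\le\ell^{-1}\|d\psi\|_{L^1}$ whenever $\psi\ge0$ and $\mu(\psi>0)\le1/2$. By truncation we may assume that $v$ is bounded. Taking $\psi=v_\pm^{q/2}$ and using the Cauchy-Schwarz inequality, we get
\[
\|v_\pm\|_{L^q}^{q/2}\le\frac q{2\ell}\,\|v_\pm\|_{L^q}^{q/2-1}\|dv\|_{L^2}.
\]
Now add the resulting bounds for $v_+$ and $v_-$.
\end{proof}

For a cell $I$ of generation $n\ge1$, let $N_I$ be the number of $\xi\in I$ for which $p(\xi,\cdot)$ hits a cone point by time $2^n$. Call $I$ \emph{$K$-good} if
\[
N_I\le Kn^2\qquad\text{and}\qquad\ell(S_{z_j})\ge\frac1{Kn}\quad\text{for }0\le j\le n .
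\]

\begin{lemma}\label{l:good}
For almost every $\xi$ there is $K$ such that $I_n(\xi)$ is $K$-good for all $n\ge1$.
\end{lemma}

\begin{proof}
This is the Borel-Cantelli argument from Masur's logarithm law \cite{Ma2}. Regard $p$ as a marked point. By \cite{Ma1}, the number of saddle connections of length at most $L$ is $O(L^2)$. Hence the sum of $N_I$ over cells of generation $n$ is $O(4^n)$, and the cells with $N_I>n^2$ have total length $O(n^{-2})$.

Suppose $\ell(S_{\xi+i4^{-j}})<1/j$. Then some saddle connection has holonomy $(x,y)$ on $S$ with $|y|<2^j/j$ and $|x+\xi y|<2^{-j}/j$. For large $j$ this forces $|y|$ to be comparable to its length on $S$. It also confines $\xi$ to an interval of length $2^{1-j}/(j|y|)$. By the quadratic bound, the sum of $1/|y|$ over these saddle connections is $O(2^j/j)$. So the set of such $\xi$ has measure $O(j^{-2})$.

Both estimates are summable, and the lemma follows.
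\end{proof}

We write $\Av_I$ for the average over $\xi\in I$.

\begin{lemma}\label{l:sweep}
If $I$ is a $K$-good cell of generation $n$ and $\psi\ge0$ is measurable on $S$, then
\[
\Av_I\int_{2^{n-1}}^{2^n}\psi(p(\xi,\tau))\,d\tau\le C_K\,n^42^n\int\psi\,d\mu .
\]
\end{lemma}

\begin{proof}
The map $(\xi,\tau)\mapsto p(\xi,\tau)$ has Jacobian $\tau\ge2^{n-1}$, and $|I|=4^{-n}$. So it suffices to show that on $I\times(0,2^n]$ this map is at most $C_Kn^4$ to one.

Remove the $N_I$ singular values of $\xi$. Over each of the remaining intervals, the map is a local isometry from a convex planar sector into $S_{z_n}$. In the metric of $S_{z_n}$ this sector has diameter at most $2$. If two of its points have the same image, the segment between them maps to a closed geodesic, so they are at least $1/(Kn)$ apart. Each sector thus contains $O(K^2n^2)$ preimages of a given point, and there are at most $Kn^2+1$ sectors.
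\end{proof}

\subsection{Integrating closed forms along an orbit}
For an $L^2$ form $\zeta$ put
\[
M_n(\zeta)(\xi)=\sup_{2^{n-1}\le T\le2^n}\Big|\int_{2^{n-1}}^T\zeta(Y_\xi)(p(\xi,\tau))\,d\tau\Big| .
\]

\begin{lemma}\label{l:cell}
Let $I$ be a $K$-good cell of generation $n$. Let $\zeta_0,\dots,\zeta_n$ be closed $L^2$ forms, let $\zeta_{-1}=0$, and put
\[
D=\max_{0\le j\le n}\max\big(\|\zeta_j-\zeta_{j-1}\|_{z_j},\ \|[\zeta_j]\|_{z_j}\big).
\]
Then $\Av_IM_n(\zeta_n)\le C_K\,n^4D$.
\end{lemma}

\begin{proof}
We may assume that the forms are real and that $D\le1$. For $\xi\in I$ and $j\le n$ we have $|\xi-\re z_j|\le4^{-j}/2$. Hence every one-form satisfies the pointwise bound
\begin{equation}\label{e:pointwise}
|\zeta(Y_\xi)|\le2^{1-j}|\zeta|_{z_j}.
\end{equation}

Let $h_j$ be the harmonic form on $S_{z_j}$ cohomologous to $\zeta_j$, and let $h_{-1}=0$. There are functions $v_j$ of median zero with
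\[
dv_j=(\zeta_j-h_j)-(\zeta_{j-1}-h_{j-1}).
\]
Then $\|h_j\|_{z_j}\le1$ and $\|dv_j\|_{z_j}\le C$, and
\[
\zeta_n=h_n+\sum_{j=0}^ndv_j .
\]
By \eqref{e:pointwise} with $j=n$ and Lemma~\ref{l:sweep}, $\Av_IM_n(h_n)\le C_Kn^4$.

Now fix $j$ and let $q=n+1$. For almost every $\xi\in I$, the function $v_j(p(\xi,\cdot))$ agrees almost everywhere on $[2^{n-1},2^n]$ with an absolutely continuous function $V$ whose derivative is $dv_j(Y_\xi)$. We have $M_n(dv_j)\le2\sup|V|$ and
\[
\sup|V|^q\le2^{1-n}\int|V|^q\,d\tau+q\int|V|^{q-1}|V'|\,d\tau .
\]
Average over $I$. By \eqref{e:pointwise}, Lemma~\ref{l:sweep} and the Cauchy-Schwarz inequality,
\[
\Av_I\sup|V|^q\le C_Kn^4\Big(\|v_j\|_{L^q}^q+q\,2^n\|v_j\|_{L^{2q-2}}^{q-1}\|dv_j\|_{z_j}\Big).
\]
By Lemma~\ref{l:sobolev}, both norms of $v_j$ are at most $C_Kn^2$. Taking $q$-th roots and using Jensen's inequality gives $\Av_IM_n(dv_j)\le C_Kn^2$. It remains to sum over $j$.
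\end{proof}

Markov's inequality, the Borel-Cantelli lemma (applied for each integer $K$) and Lemma~\ref{l:good} now give:

\begin{corollary}\label{c:cell}
Suppose that to each cell $I$ of each generation $n\ge1$ we assign closed forms $\zeta^I_0,\dots,\zeta^I_n$. Let $D_I$ be the corresponding number in Lemma~\ref{l:cell}. Then for almost every $\xi$ and all sufficiently large $n$,
\[
M_n(\zeta_n^I)(\xi)\le n^6D_I,\qquad\text{where }I=I_n(\xi).
\]
\end{corollary}

\subsection{End of the proof}
For $b\in H^1(S,\C)$ let $h(b)$ be its harmonic representative on $S$. On the time interval $[2^{n-1},2^n]$ we pass from $f$ to $\beta_{z_n}$, then to $h(c(z_n))$, and then to $h(c(\xi))$.

\head{From $f$ to $\beta_{z_n}$.} We have
\[
f-\beta_{z_n}(Y_\xi)=(\xi-z_n)\beta^x_{z_n},
\]
where $|\xi-z_n|\le2\cdot4^{-n}$ and $\|\beta^x_{z_n}\|=2^nQ(z_n)^{1/2}$. By Lemma~\ref{l:sweep}, the integral in \eqref{e:step1} below has average at most $C_Kn^4Q(z_n)^{1/2}$ over a $K$-good cell. The Borel-Cantelli argument just used, together with Corollary~\ref{c:bounds}, shows that for almost every $\xi$,
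\begin{equation}\label{e:step1}
\int_{2^{n-1}}^{2^n}\big|f-\beta_{z_n}(Y_\xi)\big|(p(\xi,\tau))\,d\tau=O(n^6).
\end{equation}

\head{From $\beta_{z_n}$ to $h(c(z_n))$.} Apply Corollary~\ref{c:cell} to the forms $\zeta_j^I=\beta_{z_j}-h(c(z_n))$, which depend only on $I$. By Corollary~\ref{c:bounds}, $D_{I_n(\xi)}=O(n^4)$ for almost every $\xi$. Therefore
\begin{equation}\label{e:step2}
M_n\big(\beta_{z_n}-h(c(z_n))\big)(\xi)=O(n^{10}).
\end{equation}

\head{From $h(c(z_n))$ to $h(c(\xi))$.} For each cell $I$ choose a basis $b_1,\dots,b_{2g}$ of $H^1(S,\C)$ that is orthonormal for the Hermitian form $\sum_{j\le n}\|b\|^2_{z_j}$. For each $k$, apply Corollary~\ref{c:cell} to the constant sequence $\zeta_j^I=h(b_k)$, for which $D_I\le C$. By linearity, for almost every $\xi$, all large $n$ and \emph{all} classes $b$,
\begin{equation}\label{e:harmonic}
M_n(h(b))(\xi)\le Cn^7\max_{j\le n}\|b\|_{z_j}.
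\end{equation}
For $b=c(z_n)-c(\xi)$ the maximum is $O(n^4)$, by Corollary~\ref{c:bounds}. Hence
\begin{equation}\label{e:step3}
M_n\big(h(c(z_n))-h(c(\xi))\big)(\xi)=O(n^{11}).
\end{equation}

Adding \eqref{e:step1}, \eqref{e:step2} and \eqref{e:step3} over $n\le1+\log_2T$, we find that for almost every $\xi$,
\begin{equation}\label{e:reduction}
\int_1^T\Big(f-h(c(\xi))(Y_\xi)\Big)(p(\xi,\tau))\,d\tau=O\big((\log T)^{12}\big).
\end{equation}
After passing to unit speed, this is Theorem~\ref{t:super} with $h_\theta=\sqrt{1+\xi^2}\;h(c(\xi))$. This form does not depend on $p$. \qed

\section{Proof of Theorem~\ref{t:exp}}

By \eqref{e:reduction}, we have to find the growth rate of the class $c(\xi)$ along the ray $a^tu^\xi S$. The difficulty is that this class varies with $\xi$, so it might lie in a slow Oseledets subspace for many $\xi$.

\subsection{Results on the Kontsevich-Zorich cocycle}
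We use the following three theorems.

\begin{theorem}[{\cite[Theorems 1.1, 1.2 and 1.4]{Fi}}]\label{t:filip}
Every $\nu$-measurable $G$-invariant subbundle of $H^1$ agrees almost everywhere with a continuous one, and is a direct sum of irreducible subbundles. The isotypic components of $H^1$ are preserved by the Hodge star operator and are mutually orthogonal for the Hodge inner product.
\end{theorem}

Isomorphic subbundles have the same exponents, so each $W_\lambda$ is a sum of isotypic components. Thus the decomposition $H^1=\bigoplus W_\lambda$ respects the Hodge decomposition, and it is orthogonal for both the Hodge inner product and the intersection form.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CE}}]\label{t:CE}
For almost every $\xi$, the orbit $\{a^tu^\xi S\}_{t\ge0}$ is equidistributed with respect to $\nu$, and for every nonzero class $b$ the limit of $\frac1t\log\|b\|_{\xi+ie^{-2t}}$ as $t\to\infty$ exists.
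\end{theorem}

In \cite{CE} this is stated for rotations $r_\theta$ in place of $u^\xi$, and for the integer valued cocycle. The two versions are equivalent. Indeed $a^tu^\xi=A_ta^tr_\theta$ for a suitable $\theta=\theta(\xi)$, with $A_t$ converging to a diagonal matrix. Also, the two norms are comparable during visits to a compact set, and the gaps between visits are $o(t)$. Equidistribution passes to our finite cover because any limit measure there is $a^t$-invariant and absolutely continuous with respect to the $a^t$-ergodic measure $\nu$.

\begin{theorem}[{\cite[Theorem 1.3]{BEW}}]\label{t:BEW}
Let $V\subset H^1$ be an irreducible subbundle. Every $P$-invariant probability measure on the projective bundle $\PP(V)$ that projects to $\nu$ is carried by the top Oseledets subspaces of $a^t$ in $V$.
\end{theorem}

We carry out the construction of Section~\ref{s:construction} with $\cL=\bigoplus\cL_\lambda$, where $\cL_\lambda$ is a Lagrangian subspace of the fiber of $W_\lambda$ at $S$. Write $c=\sum c_\lambda$ accordingly. By Lemma~\ref{l:identities}(c), $f$ fails to detect $W_\lambda$ exactly when $c_\lambda(z)$ has no $(0,1)$ part on $S_z$ for any $z$. By \eqref{e:isometry} this means that $c_\lambda\equiv0$. Thus
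\begin{equation}\label{e:detect}
f\text{ detects }W_\lambda\quad\Longleftrightarrow\quad c_\lambda\not\equiv0 .
\end{equation}
If $f$ detects none of the $W_\lambda$, then $c\equiv0$, and \eqref{e:reduction} gives the polylogarithmic bound in the theorem.

Fix $\lambda$ and write $W=W_\lambda$ and $z(\xi,t)=\xi+ie^{-2t}$. By Corollary~\ref{c:bounds} and \eqref{e:increment}, for almost every $\xi$ we have $\|c_\lambda(z)-c_\lambda(\xi)\|_z=O(t^4)$ along $z=z(\xi,t)$. So by Theorem~\ref{t:CE} the limit
\begin{equation}\label{e:chi}
\chi(\xi)=\lim_{t\to\infty}\frac{\log^+\|c_\lambda(\xi)\|_{z(\xi,t)}}t
=\lim_{t\to\infty}\frac{\log^+\|c_\lambda(z(\xi,t))\|_{z(\xi,t)}}t
\end{equation}
exists almost everywhere. We will show that $\chi=\lambda$ almost everywhere if $c_\lambda\not\equiv0$.

\subsection{A positive exponent is the top exponent}

\begin{claim}\label{cl:top}
For almost every $\xi$, if $\chi(\xi)>0$ then $\chi(\xi)=\lambda$.
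\end{claim}

\begin{proof}
Let $E\subset\{\chi>0\}$ be any bounded set of positive measure. It is enough to show that the average of $\chi$ over $E$ is $\lambda$. As in \cite[\S3]{CE}, we produce a $P$-invariant measure by averaging along rays.

Regard $W\otimes\C$ as a real bundle, and let $\PP$ be its projectivization. Away from the isolated zeros of $c_\lambda$, define
\[
\Phi(\xi,t)=\big(a^tu^\xi S,\ [c_\lambda(z(\xi,t))]\big)\in\PP,
\]
and put
\[
\hat\nu_T=\frac1{T|E|}\int_E\int_0^T\delta_{\Phi(\xi,t)}\,dt\,d\xi .
\]
By Theorem~\ref{t:CE} the projections of the $\hat\nu_T$ converge to $\nu$. The fibers of $\PP$ are compact, so along a sequence $T\to\infty$ the $\hat\nu_T$ converge to a probability measure $\hat\nu$ that projects to $\nu$.

We check that $\hat\nu$ is invariant under $A=a^ru^s$. Put $(\xi',t')=(\xi+se^{-2t},t+r)$, so that $Aa^tu^\xi=a^{t'}u^{\xi'}$. The points $z=z(\xi,t)$ and $z'=z(\xi',t')$ are a fixed hyperbolic distance apart. For almost every $\xi\in E$, as $t\to\infty$,
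\begin{equation}\label{e:flat}
\|c_\lambda(z')-c_\lambda(z)\|_{z'}=O(1),\qquad\|c_\lambda(z)\|_{z'}\to\infty .
\end{equation}
The first statement follows from \eqref{e:increment} and the second from $\chi(\xi)>0$. So $A\Phi(\xi,t)$ and $\Phi(\xi',t')$ lie in the same fiber, and the angle between them tends to zero. For a continuous compactly supported function $\psi$ on $\PP$, dominated convergence now gives
\[
\int\psi\circ A\,d\hat\nu_T=\frac1{T|E|}\int_0^T\!\!\int_E\psi\big(\Phi(\xi+se^{-2t},t+r)\big)\,d\xi\,dt+o(1).
\]
Since $|E\triangle(E+\delta)|\to0$ as $\delta\to0$, the right side is $\int\psi\,d\hat\nu_T+o(1)$. Thus $\hat\nu$ is $P$-invariant.

The real bundle $W\otimes\C\cong W\oplus W$ is a direct sum of irreducible bundles $V_k$, each with top exponent $\lambda$. The set of lines with nonzero $V_k$ component is $P$-invariant. By ergodicity, the restriction of $\hat\nu$ to this set projects to a multiple of $\nu$. If this restriction is nonzero, push it to $\PP(V_k)$ and apply Theorem~\ref{t:BEW}. We conclude that $\hat\nu$-almost every line has Lyapunov exponent $\lambda$. Hence the bounded continuous function $\sigma([b])=\log(\|a^1b\|/\|b\|)$, defined with the Hodge norm, satisfies Furstenberg's formula
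\[
\int\sigma\,d\hat\nu=\lambda .
\]

On the other hand, let $L(t)=\log\|c_\lambda(z(\xi,t))\|_{z(\xi,t)}$. By \eqref{e:flat} with $A=a^1$,
\[
\sigma(\Phi(\xi,t))=L(t+1)-L(t)+o(1).
\]
The time averages of this expression converge to $\chi(\xi)$. By dominated convergence, $\int\sigma\,d\hat\nu$ is the average of $\chi$ over $E$.
\end{proof}

\subsection{The exponent is positive}
Assume now that $\lambda>0$ and $c_\lambda\not\equiv0$. The bundle $W$ may have zero exponents, and we must show that $c_\lambda(\xi)$ avoids them. We use a quantitative form of the subharmonicity of Hodge norms; compare \cite{Fo2} and \cite[\S3]{Fi}.

Let $\Av_w$ denote the rotation invariant average over $z$ in the hyperbolic circle of radius $1$ about $w\in\HH$. Let $W_z^{1,0}$ be the space of classes in $W\otimes\C$ that have type $(1,0)$ on $S_z$. Let $\pi_z$ be the projection of a class to its $(0,1)$ part on $S_z$. Define
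\[
\rho(S_w)=\min\big\{\Av_w\|\pi_z\alpha\|_z^2\ :\ \alpha\in W_w^{1,0},\ \|\alpha\|_w=1\big\}.
\]
This number depends only on the surface $S_w$. The same formula, applied on each Teichm\"uller disk, defines a continuous function $\rho\ge0$ on $\cM$. Put $\kappa=\log(1+e^{-2}\rho)$.

We will compute in coordinates. Choose a symplectic basis $e_j,e_j^*$ of the fiber of $W$ at $S$, with $e_j\in\cL_\lambda$ and $\int e^*_j\wedge e_l=\delta_{jl}$. The space $W_z^{1,0}$ has a basis
\[
\alpha_j(z)=e_j^*+\sum_l\Pi_{jl}(z)e_l ,
\]
where the period matrix $\Pi$ is symmetric and holomorphic in $z$. The Gram matrix of this basis is $\Gamma=2\im\Pi$. It is positive definite and harmonic in $z$. Identify $b\in\cL_\lambda\otimes\C$ with its column of coordinates $b_j=\int\alpha_j\wedge b$. Then
\begin{equation}\label{e:gram}
\tfrac12\|b\|_z^2=\|\pi_zb\|_z^2=b^*\Gamma(z)^{-1}b .
\end{equation}
The first equality holds because $\int b\wedge\bar b=0$. The second holds because $\|\pi_zb\|_z$ is the norm of the functional $\alpha\mapsto\int\alpha\wedge b$ on $W^{1,0}_z$.

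\begin{lemma}\label{l:submean}
We have $\int\kappa\,d\nu>0$. If $b$ is a holomorphic function with values in $\cL_\lambda\otimes\C$ that does not vanish on the closed disk of radius $1$ about $w$, then
\[
\Av_w\log\|b(z)\|_z^2\ \ge\ \log\|b(w)\|_w^2+\kappa(S_w).
\]
\end{lemma}

\begin{proof}
Suppose $\rho(X)=0$. Then some nonzero class in the fiber of $W\otimes\C$ at $X$ has type $(1,0)$ along a circle. Since $\Pi$ is holomorphic, it has type $(1,0)$ on all of $GX$. The classes with this last property form a $G$-invariant measurable subbundle. Their Hodge norms are constant along orbits, because $\|\alpha\|^2=i\int\alpha\wedge\bar\alpha$. So their real parts form an invariant subbundle of $W$ all of whose exponents vanish. Every irreducible subbundle of $W$ has top exponent $\lambda>0$, so this subbundle is zero almost everywhere. Hence $\rho>0$ almost everywhere, which proves the first assertion.

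Let $N(z)=b(z)^*\Gamma(z)^{-1}b(z)$ and $v=\Gamma(w)^{-1}b(w)$. Put $F(z)=b(z)-\Gamma(z)v$. Then
\[
N=F^*\Gamma^{-1}F+\big(2\re(v^*b)-v^*\Gamma v\big).
\]
The term in parentheses is harmonic and equals $N(w)$ at $w$. Therefore
\[
\Av_wN-N(w)=\Av_wF^*\Gamma^{-1}F .
\]
Let $k(z)=(\Pi(z)-\Pi(w))\bar v$. Then $F$ is the sum of a holomorphic function and $-i\bar k$. Since $k(w)=0$, these two summands are orthogonal on the circle, for any constant inner product. Harnack's inequality gives $e^{-1}\Gamma(w)\le\Gamma(z)\le e\,\Gamma(w)$ on the circle. As $\Gamma$ is real, it follows that
\[
\Av_wF^*\Gamma^{-1}F\ \ge\ e^{-1}\Av_wk^*\Gamma(w)^{-1}k\ \ge\ e^{-2}\Av_wk^*\Gamma^{-1}k .
\]
The class $\alpha=\sum\bar v_j\alpha_j(w)$ has $\|\alpha\|^2_w=N(w)$, and $\alpha+k(z)\in W_z^{1,0}$. So \eqref{e:gram} gives $k^*\Gamma^{-1}k=\|\pi_z\alpha\|_z^2$. Altogether,
\begin{equation}\label{e:mean}
\Av_wN\ge\big(1+e^{-2}\rho(S_w)\big)N(w).
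\end{equation}

Finally, let $\psi$ be holomorphic in the disk and continuous on its closure, with $2\re\psi=\log N$ on the circle. Applying \eqref{e:mean} to $e^{-\psi}b$ gives
\[
1\ge e^{\kappa(S_w)}N(w)\exp(-\Av_w\log N).
\]
By \eqref{e:gram}, this is the required inequality.
\end{proof}

\begin{claim}\label{cl:positive}
We have $\chi>0$ almost everywhere.
\end{claim}

\begin{proof}
Let $\varphi(\xi,t)=\log\|c_\lambda(z)\|^2_z$ with $z=z(\xi,t)$. At almost every boundary point, $c_\lambda$ has a nonzero nontangential limit by Privalov's theorem, and the positive harmonic function $\operatorname{tr}\Gamma$ has a finite one. By \eqref{e:gram}, $\varphi$ is then bounded below as $z$ approaches that point nontangentially. If moreover $\chi=0$ there, then \eqref{e:chi} and \eqref{e:increment} show that $\varphi/t\to0$ nontangentially.

Suppose that $\chi=0$ on a set of positive measure. For $E\subset\R$ let $E_t$ be the $e^{-2t}$-neighborhood of $E$. By Egorov's theorem there is a compact set $E$ with $|E|>0$ such that
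\[
\sup_{\xi\in E_{t-2}}|\varphi(\xi,t)|=o(t).
\]
Fix a large $t_0$, and for $T>t_0$ put
\begin{align*}
\Omega&=\{(\xi,t):t_0\le t\le T,\ \xi\in E_t\},\\
\Omega^+&=\{(\xi,t):t_0-1\le t\le T+1,\ \xi\in E_{t-2}\}.
\end{align*}
Then $\sup_{\Omega^+}|\varphi|=o(T)$. Also
\[
|\Omega^+\setminus\Omega|=\int_{t_0-3}^{T-1}|E_t|\,dt-\int_{t_0}^T|E_t|\,dt\le3|E_{t_0-3}| ,
\]
which is bounded independently of $T$.

In the coordinates $(\xi,t)$, the closed disk of radius $1$ about $(\xi,t)$ consists of the points $\Theta_{r,s}(\xi,t)=(\xi+se^{-2t},t+r)$, where $(r,s)$ ranges over a fixed set with $|r|\le1/2$ and $|s|\le2$. The circle average is an average over $(r,s)$ with respect to a fixed probability measure. Each $\Theta_{r,s}$ preserves $d\xi\,dt$ and maps $\Omega$ into $\Omega^+$. Hence $|\Omega\triangle\Theta_{r,s}\Omega|$ is bounded, and
\[
\int_\Omega(\varphi\circ\Theta_{r,s}-\varphi)\,d\xi\,dt=o(T)
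\]
uniformly in $(r,s)$. Averaging over the circle and using Lemma~\ref{l:submean}, we obtain
\[
\int_E\int_{t_0}^T\kappa(a^tu^\xi S)\,dt\,d\xi\le\int_\Omega\kappa(a^tu^\xi S)\,d\xi\,dt=o(T).
\]
This contradicts Theorem~\ref{t:CE}, since $\kappa\ge0$ is continuous and $\int\kappa\,d\nu>0$.
\end{proof}

Claims~\ref{cl:top} and~\ref{cl:positive} show that $\chi=\lambda$ almost everywhere whenever $c_\lambda\not\equiv0$. (For $\lambda=0$ the first claim suffices.) Taking the maximum over $\lambda$ and using \eqref{e:detect}, we get
\begin{equation}\label{e:growth}
\lim_{t\to\infty}\frac1t\log^+\|c(\xi)\|_{z(\xi,t)}=\lambda(f)\qquad\text{for almost every }\xi .
\end{equation}

\subsection{From cohomology back to ergodic integrals}
The lower bound requires that a long orbit segment see all of the homology. The following lemma is a variant of arguments in \cite{Zo,DHL}.

\begin{lemma}\label{l:loops}
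There are a nonempty open set $O\subset\cM$ and $L>0$ with the following property. Let $X\in O$, and let $\gamma$ be a vertical segment of length $L$ in $X$ that avoids the cone points. Then there are loops $\gamma_1,\dots,\gamma_{2g}$, each made of at most $L$ subsegments of $\gamma$ and at most $L$ horizontal segments of length at most $1$, such that every class $b$ has Hodge norm on $X$ at most $L\max_k|b(\gamma_k)|$.
\end{lemma}

\begin{proof}
Choose $X_0\in\cM$ with no vertical saddle connection and no closed vertical leaf. Every infinite vertical half-leaf of $X_0$ is dense. Choose loops that avoid the cone points and form a basis of homology. On all $X$ in a small neighborhood of $X_0$, these loops have bounded length, their periods control the Hodge norm, and for some $\delta\in(0,1/10)$ the $10\delta$-balls about their points are embedded Euclidean disks.

After shrinking the neighborhood, there is $L_0$ such that every vertical segment of length $L_0$ in $X$ is $\delta$-dense. Otherwise a limit of longer and longer segments, on surfaces tending to $X_0$, would be an infinite vertical path in $X_0$ that is not dense. Such a path passes through cone points at most once, so it contains an infinite half-leaf. This is impossible.

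Let $L\ge L_0+2$. Along each of the chosen loops take points at spacing at most $\delta$. Move each of them by at most $\delta$ to a point of $\gamma$ that is at distance at least $1$, along $\gamma$, from the ends of $\gamma$. Join consecutive points by a vertical segment followed by a horizontal one, both of length at most $3\delta$. The vertical segments lie in $\gamma$, and the new loop is homotopic to the old one. Enlarging $L$ completes the proof.
\end{proof}

Fix a regular point $p$. Let $\xi$ be such that the orbit $p(\xi,\cdot)$ is infinite and such that \eqref{e:harmonic}, \eqref{e:reduction}, \eqref{e:growth} and the conclusions of Theorem~\ref{t:CE} hold. Put $b=c(\xi)$ and
\[
J(T)=\int_0^Th(b)(Y_\xi)(p(\xi,\tau))\,d\tau .
\]
By \eqref{e:growth}, $\max_{j\le n}\|b\|_{z_j}\le2^{(\lambda(f)+o(1))n}$. So \eqref{e:harmonic} gives $|J(T)|\le T^{\lambda(f)+o(1)}$.

Conversely, suppose that $J(T)=O(T^{\lambda'})$ for some $\lambda'\ge0$. Since $\nu(O)>0$, there are arbitrarily large $t$ with $a^tu^\xi S\in O$. On that surface, $\gamma=\{p(\xi,\tau):0\le\tau\le Le^t\}$ is a vertical segment of length $L$. The integral of $h(b)$ over any subsegment of $\gamma$ is $O(e^{\lambda't})$. The horizontal segments in Lemma~\ref{l:loops} have length at most $e^{-t}$ on $S$, so the integrals of $h(b)$ over them are bounded. The lemma therefore gives $\|b\|_{z(\xi,t)}=O(e^{\lambda't})$ for these $t$. By \eqref{e:growth}, $\lambda'\ge\lambda(f)$.

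Thus $\limsup_{T\to\infty}\log^+|J(T)|/\log T=\lambda(f)$, and by \eqref{e:reduction} the same holds for $I_T(f,p,\theta)$. This treats the upward directions. Replacing $\omega$ by $-\omega$ changes neither $\cM$ nor $\lambda(f)$, and gives the downward ones.

Finally, a function of mean zero does not detect $W_1$, so its exponent is at most $\lambda_2$. If $\lambda_2>0$, the functions of mean zero that do not detect $W_{\lambda_2}$ form a closed subspace. It is proper, because it does not contain $\overline{\alpha/\omega}$ when $\alpha\ne0$ is a holomorphic form on $S$ with class in $W_{\lambda_2}\otimes\C$. \qed

\begin{thebibliography}{EMM}

\bibitem[AF]{AF} J.~Athreya and G.~Forni, \emph{Deviation of ergodic averages for rational polygonal billiards}, Duke Math. J. 144 (2008).

\bibitem[Ba]{Ba} M.~Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007).

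\bibitem[Be1]{Be1} J.~Beck, \emph{Super-uniformity of the typical billiard path}, in: An Irregular Mind, Bolyai Soc. Math. Stud. 21 (2010).

\bibitem[Be2]{Be2} J.~Beck, \emph{From Khinchin's conjecture on strong uniformity to superuniform motions}, Mathematika 61 (2015).

\bibitem[BC]{BC} J.~Beck and W.~W.~L.~Chen, \emph{Super-fast spreading of billiard orbits in rational polygons and geodesics on translation surfaces}, arXiv:2201.01959.

\bibitem[BCY]{BCY} J.~Beck, W.~W.~L.~Chen and Y.~Yang, \emph{Quantitative behavior of non-integrable systems (IV)}, arXiv:2012.12038.

\bibitem[BEW]{BEW} C.~Bonatti, A.~Eskin and A.~Wilkinson, \emph{Projective cocycles over $SL(2,\R)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).

\bibitem[Bu]{Bu} A.~Bufetov, \emph{Limit theorems for translation flows}, Ann. of Math. 179 (2014).

\bibitem[CE]{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

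\bibitem[DHL]{DHL} V.~Delecroix, P.~Hubert and S.~Leli\`evre, \emph{Diffusion for the periodic wind-tree model}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[EFW]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich-Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EM]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fi]{Fi} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich-Zorich cocycle}, Invent. Math. 205 (2016).

\bibitem[Fo1]{Fo1} G.~Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997).

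\bibitem[Fo2]{Fo2} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[Ga]{Ga} J.~Garnett, \emph{Bounded Analytic Functions}, Grad. Texts in Math. 236, Springer, 2007.

\bibitem[Ko]{Ko} P.~Koosis, \emph{Introduction to $H_p$ Spaces}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem[Kr]{Kr} U.~Krengel, \emph{On the speed of convergence in the ergodic theorem}, Monatsh. Math. 86 (1978).

\bibitem[Ma1]{Ma1} H.~Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[Ma2]{Ma2} H.~Masur, \emph{Logarithmic law for geodesics in moduli space}, Contemp. Math. 150 (1993).

\bibitem[Zo]{Zo} A.~Zorich, \emph{Deviation for interval exchange transformations}, Ergodic Theory Dynam. Systems 17 (1997).

\end{thebibliography}

\end{document}
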